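\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\DD{\mathbb{D}}
\def\HH{{\mathcal H}}
\def\B{{\mathcal B}}
\def\X{{\mathcal X}}
\def\U{{\mathcal U}}
\def\W{{\mathcal W}}
\def\NN{{\mathcal N}}
\def\A{{\mathfrak A}}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\ddt{\frac{\dd}{\dd t}}
\def\dist{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[The Michelson-Sivashinsky equation]
{Global attractor and flame speed for the\\ Michelson-Sivashinsky equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B41, 35B42, 35K55, 80A25}
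\keywords{Michelson-Sivashinsky equation, pole solutions, global attractor, inertial manifold, self-acceleration}

\begin{document}

\begin{abstract}
We study the Michelson-Sivashinsky equation for wrinkled flames
$$
h_t+\tfrac12h_x^2=\nu h_{xx}+|D|h
$$
on the circle, for arbitrary $\nu\in(0,1)$ and arbitrary $H^1$ data. We prove that the global attractor consists of pole solutions with fewer than $1/\nu$ pairs of poles, and that every front is exponentially asymptotic to a pole solution. Every front has an asymptotic speed, equal to $2\nu n(1-\nu n)$ for some integer $n$, and hence at most $1/2$ however wide the channel is. For the related model of expanding flames, the mean radius is $t+O(\log^2t)$. Thus neither model self-accelerates in the absence of noise. The proofs rest on a triangular structure of the equation and on a family of invariant sets whose attractors coincide.
\end{abstract}

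\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent
In 1977, Sivashinsky \cite{SIV} derived the nonlocal equation
\begin{equation}
\label{MS}
h_t+\tfrac12h_x^2=\nu h_{xx}+|D|h,
\end{equation}
and studied it numerically with Michelson \cite{MIS}. The unknown is $h=h(x,t):\T\times\R^+\to\R$, where
$$\T=\R/2\pi\mathbb Z,$$
and $|D|$ is the Fourier multiplier with symbol $|k|$. Physically, $h$ is the displacement of a premixed flame from a flat one travelling downwards in a channel. The nonlocal term produces the Darrieus-Landau instability, and $\nu\in(0,1)$ is inversely proportional to the width of the channel. Writing $\av{\cdot}$ for the mean over $\T$, we have
$$
-\ddt\av{h}=\tfrac12\av{h_x^2}.
$$
This quantity is the gain in speed due to wrinkling, in units that do not depend on the width.

Following Lee and Chen \cite{LC}, Thual, Frisch and H\'enon \cite{TFH} showed that \eqref{MS} has {\it pole solutions}
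\begin{equation}
\label{poles}
h(x,t)=\av{h(t)}-2\nu\sum_{j=1}^n\log|1-\zeta_j(t)\e^{-ix}|^2,\qquad|\zeta_j|<1,
\end{equation}
where the $\zeta_j$ solve a system of ODEs. Each $\zeta_j\ne0$ gives a conjugate pair of complex poles of $h_x$. A steady front with $n$ pairs of poles travels at the speed
\begin{equation}
\label{Un}
U_n=2\nu n(1-\nu n)\leq\tfrac12.
\end{equation}
Within this class, then, the speed of steady flames saturates as the channel widens.

Direct simulations give a different picture. In wide channels new cusps keep appearing, and the front moves faster than \eqref{Un} allows \cite{GS,OGKP}. The effect is stronger for expanding flames. Their radius $r=r(x,t)$, with $x\in\T$ the polar angle, obeys in suitable units the equation
\begin{equation}
\label{EX}
r_t=1+\frac{r_x^2}{2R^2}+\frac{\nu}{R^2}\,r_{xx}+\frac{\gamma}{R}\,|D|r,\qquad R(t)=\av{r(t)},
\end{equation}
with $\gamma>0$. Filyand, Sivashinsky and Frankel \cite{FSF} observed numerically a superlinear growth of $R$, in line with the experimental law $t^{3/2}$. Solutions with finitely many poles do not behave in this way \cite{KOP}. Two questions have therefore accompanied the model since \cite{TFH,GS,FSF}.

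\smallskip
\begin{itemize}
\item[{\bf (Q1)}] Do pole solutions describe the longterm behavior of {\it all} solutions to \eqref{MS}?
\item[{\bf (Q2)}] Can \eqref{MS} or \eqref{EX} produce self-acceleration without noise?
\end{itemize}
\smallskip

The prevailing explanation of the simulations is that they amplify round-off errors \cite{JOU,KOP,OGKP}. It is supported by the linear stability analysis of Vaynblat and Matalon \cite{VM}. That analysis, however, is local, and a general initial datum does not have the form \eqref{poles}. Approximating the datum by poles only gives information on bounded time intervals. For general data, Granero-Belinch\'on and Hunter \cite{GH} proved analyticity and the existence of a compact attractor for a class of equations containing \eqref{MS}, with bounds that deteriorate as $\nu\to0$. Steady states in that class were recently studied by bifurcation methods in \cite{CGS}. To the best of our knowledge, both questions have remained open, and no bound on the speed uniform in $\nu$ was known. For the related Kuramoto-Sivashinsky equation, the published bounds on the mean energy also grow with the size of the domain (see \cite{GJO,IKX}).

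The aim of this paper is to answer (Q1) affirmatively and (Q2) negatively. Our argument resembles, and in Lemma \ref{coincide} follows, the scheme introduced by Dell'Oro, Goubet, Mammeri and Pata \cite{DGMP} for the Benjamin-Bona-Mahony equation with memory. Those authors use a family of functionals in whose differential inequalities the nonlinear error carries a small parameter, and they change the parameter along the way. They also restrict the semigroup to invariant sets which exhaust the phase space, and prove that the attractors of the restrictions coincide. Here the functionals are weighted Fourier norms of $\e^{-h/2\nu}$, and the invariant sets are the pole manifolds. Viewing poles as zeros of the Cole-Hopf transform is classical for the Burgers equation \cite{CC}, and so is the use of exponential Fourier weights \cite{FT}. The new ingredient is that the Cole-Hopf transform of {\it any} solution solves a triangular system, in which each Fourier mode is driven only by the higher ones.

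\subsection*{Plan of the paper}
Sections \ref{S2} and \ref{S3} fix the setting, and Section \ref{S4} contains the main results. After two ODE lemmas (Section \ref{S5}), we derive the triangular system in Section \ref{S6}. The family of functionals is studied in Section \ref{S7}, the invariant sets in Section \ref{S8}, and their attractors in Section \ref{S9}. The theorems are proved in Sections \ref{S10}-\ref{S12}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Functional Setting and Notation}
\label{S2}

\subsection{Geometric spaces}
For a real function $v$ on $\T$ we put $\|v\|^2=\av{v^2}$ and $\hat v_k=\av{v\e^{-ikx}}$. Since $\sum_{k\ne0}k^{-2}<4$,
\begin{equation}
\label{sob}
\|v-\av{v}\|_{L^\infty}\leq\sum_{k\ne0}|\hat v_k|\leq2\|v_x\|.
\end{equation}
The phase space is
$$
\HH=\{h\in H^1(\T):\av{h}=0\},\qquad\|h\|_\HH=\|h_x\|.
$$
We also use the Banach algebra $\W$ of functions with $\sum(1+|k|)|\hat v_k|<\infty$. It embeds in $C^1(\T)$, and $H^2(\T)$ embeds compactly in it. By the Wiener-L\'evy theorem, the logarithm is a smooth map from the strictly positive elements of $\W$ into $\W$.

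The linear growth rates of \eqref{MS} and the number of unstable wavenumbers are
$$
\lambda_k=k-\nu k^2\qquad\text{and}\qquad N=\max\{k\in\N:\nu k<1\}.
$$
Note that $U_n=2\nu\lambda_n$.

\subsection{Pole manifolds}
For $n\geq0$, let
$$
\DD_n=\big\{h\in\HH:\ \e^{-h/2\nu}\text{ is a trigonometric polynomial of degree at most }n\big\}.
$$
By the Fej\'er-Riesz theorem, $\DD_n$ is exactly the set of zero-mean profiles of the form \eqref{poles}, with $\zeta_j=0$ allowed. These sets are closed and increase with $n$. Their union is dense in $\HH$, as one sees by taking the Fej\'er means of $\e^{-h/2\nu}$.

\subsection{Coordinates}
\label{coord}
Let $\X$ be the real Banach space of complex sequences $c=(c_k)_{k\geq1}$ with finite norm $|c|=\sum(1+k)|c_k|$, and let $P_n$ be the projection on the first $n$ entries. Set
$$
p_c=1+2\operatorname{Re}\sum_{k\geq1}c_k\e^{ikx},\qquad\U=\{c\in\X:\min p_c>0\}.
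$$
On the open convex set $\U$ we have the smooth injective map
$$
\Psi:\U\to\HH,\qquad\Psi(c)=-2\nu\big(\log p_c-\av{\log p_c}\big).
$$
Any $h\in\HH\cap H^2(\T)$ equals $\Psi(c)$ with $c_k=a_k/a_0$, where the $a_k$ are the Fourier coefficients of $\e^{-h/2\nu}$. We call $c$ the {\it coordinates} of $h$. Each $c_k$ is a smooth function of $h\in\HH$. Hence $\DD_n=\Psi(\U\cap P_n\X)$ is a smooth submanifold of $\HH$ of dimension $2n$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Solution Semigroup}
\label{S3}

\noindent
Both models can be written as
\begin{equation}
\label{base}
\phi_t=\alpha(\phi_{xx}+\phi_x^2)+\beta|D|\phi,
\end{equation}
with positive $\alpha,\beta$ depending only on time. For \eqref{MS} we take
$$
\phi=-\frac{h}{2\nu},\qquad\alpha=\nu,\qquad\beta=1.
$$
For \eqref{EX}, with $R_0=R(0)>0$, we take
\begin{equation}
\label{exvar}
\phi=\frac{r-R_0-t}{2\nu},\qquad\alpha=\frac{\nu}{R^2},\qquad\beta=\frac{\gamma}{R},\qquad R=R_0+t+2\nu\av{\phi}.
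\end{equation}
The first problem is semilinear parabolic, and the second becomes so after the change of time $\dd\tau=R^{-2}\dd t$. By standard theory, both are locally well posed in $H^1(\T)$. Solutions are smooth in $x$ for $t>0$, and up to $t=0$ if the datum is smooth.

Averaging \eqref{base}, and multiplying it by $-2\phi_{xx}$, we find
\begin{gather}
\label{mean}
\ddt\av{\phi}=\alpha\|\phi_x\|^2,\\
\label{energy}
\ddt\|\phi_x\|^2+\alpha\|\phi_{xx}\|^2\leq\frac{\beta^2}{\alpha}\|\phi_x\|^2.
\end{gather}
In the second case, \eqref{mean} gives
\begin{equation}
\label{Rlow}
\av{\phi(t)}\geq0\qquad\text{and}\qquad R(t)\geq R_0+t.
\end{equation}
The ratio $\beta^2/\alpha$ is constant in both cases. So $\|\phi_x\|$ and $\av{\phi}$ remain bounded on bounded time intervals, and solutions are global. In particular, if $h$ solves \eqref{MS} with $h(0)=h_0\in\HH$, the formula
$$
S(t)h_0=h(t)-\av{h(t)}
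$$
defines a strongly continuous semigroup on $\HH$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Statement of the Main Results}
\label{S4}

\begin{definition}
Let $\DD\subset\HH$ be closed, with $S(t)\DD\subset\DD$ for all $t\geq0$. A compact set $\A\subset\DD$ is the {\it global attractor} on $\DD$ if $S(t)\A=\A$ for all $t\geq0$, and $\A$ attracts the bounded subsets of $\DD$ in the Hausdorff semidistance.
\end{definition}

The attractor exists whenever there is a compact absorbing set, and it contains every bounded set $\mathcal E\subset\DD$ with $S(t)\mathcal E=\mathcal E$ for all $t\geq0$ (see \cite[Chapter I]{TEM}). The first two theorems answer (Q1).

\begin{theorem}
\label{T1}
For every $\nu\in(0,1)$, the semigroup $S(t)$ has a global attractor $\A$ on $\HH$, and
$$\A\subset\DD_N.$$
The Hausdorff and the fractal dimension of $\A$ both equal $2N$.
\end{theorem}

In particular, every steady, time-periodic or recurrent front is a pole solution with fewer than $1/\nu$ pairs of poles.

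\begin{theorem}
\label{T2}
Let $\nu(n+1)>1$, so that $\lambda_{n+1}<0$. There is $C=C(\nu,n)$ such that
$$
\dist_\HH(S(t)h_0,\DD_n)\leq C\e^{\lambda_{n+1}t},\qquad\forall h_0\in\HH,\ \forall t\geq3.
$$
If $n$ is large enough, depending only on $\nu$, there is also $T=T(\nu,n)$ such that every $h_0\in\HH$ admits $\tilde h_0\in\DD_n$ with
$$
\|S(t)h_0-S(t-T)\tilde h_0\|_\HH\leq C\e^{\lambda_{n+1}t},\qquad\forall t\geq T.
$$
\end{theorem}

Thus, when $1/\nu\notin\N$, the set $\DD_N$ is an explicit inertial manifold of the least possible dimension. The next two theorems answer (Q2).

\begin{theorem}
\label{T3}
For every solution to \eqref{MS} with $h_0\in\HH$, there are an integer $n\in[0,1/\nu]$ and a constant $C$ such that
$$
\|h(t)+U_nt\|_{L^\infty}\leq C\log(2+t),\qquad\forall t\geq0,
$$
and $S(t)h_0$ approaches $\DD_n$ exponentially fast. The logarithm can be dropped if $1/\nu\notin\N$. Consequently,
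$$
\lim_{T\to\infty}\frac1T\int_0^T\tfrac12\av{h_x^2}\,\dd t=U_n\leq\tfrac12.
$$
Each of the values $U_0,\dots,U_N$ occurs.
\end{theorem}

\begin{theorem}
\label{T4}
Let $r$ solve \eqref{EX} with $r(0)\in H^1(\T)$ of mean $R_0>0$. There is a constant $C$, depending on the datum and on $\nu,\gamma$, such that
$$
R_0+t\leq R(t)\leq\max_xr(x,t)\leq t+C\log^2(2+t),\qquad\forall t\geq0.
$$
The last inequality is optimal: for a residual set of data of mean $R_0$,
$$
\limsup_{t\to\infty}\frac{\max_xr(x,t)-t}{\log^2t}\geq\frac{\gamma^2R_0}{16}.
$$
\end{theorem}

\begin{remark}
Even solutions of \eqref{MS} describe a channel with Neumann conditions at the walls, so that case is included. We do not prove that every front converges to a steady one. Theorem \ref{T2} reduces this further question to the ODEs for the poles. Nor do the theorems say anything about equations with noise.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
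\section{Two Lemmas from ODEs}
\label{S5}

\begin{lemma}
\label{ODE1}
Let $p,q>0$, and let $y$ be locally Lipschitz on $(0,\infty)$ with $y'+y^2/p\leq q$ almost everywhere. Then
$$y(t)\leq\sqrt{pq}+p/t,\qquad\forall t>0.$$
\end{lemma}

\begin{proof}
For $s>0$, the function $z(t)=\sqrt{pq}+p/(t-s)$ satisfies $z'+z^2/p>q$ on $(s,\infty)$ and tends to $+\infty$ as $t\downarrow s$. By comparison, $y\leq z$ on $(s,\infty)$. Now let $s\to0$.
\end{proof}

\begin{lemma}
\label{ODE2}
Let $\lambda,\mu\in\R$, and let $\omega(t)$ be either $1$ or $1+t$. Suppose that $a:[0,\infty)\to\mathbb C$ satisfies $a'-\lambda a=O(\omega\e^{\mu t})$. Then
$$
a(t)=\begin{cases}
O(\omega\e^{\mu t})&\text{if }\lambda<\mu,\\
O((1+t)\omega\e^{\mu t})&\text{if }\lambda=\mu,\\
\ell\e^{\lambda t}+O(\omega\e^{\mu t})\ \text{ for some }\ell\in\mathbb C&\text{if }\lambda>\mu.
\end{cases}
$$
\end{lemma}

\begin{proof}
Integrate $(\e^{-\lambda t}a)'=O(\omega\e^{(\mu-\lambda)t})$ over $(0,t)$ in the first two cases, and over $(t,\infty)$ in the third.
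\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Triangular System}
\label{S6}

\noindent
Given a solution $\phi$ to \eqref{base}, we set
$$
\psi=\e^\phi,\qquad a_k=\hat\psi_k,\qquad b_k=\hat\phi_k.
$$
As $\psi$ is positive, Jensen's inequality gives
\begin{equation}
\label{a0}
\e^{\av{\phi}}\leq a_0,\qquad\text{while}\qquad|a_k|\leq a_0\leq\max\psi.
\end{equation}

\begin{proposition}
\label{tri}
For every $k\geq0$ and $t>0$,
\begin{equation}
\label{TRI}
a_k'=(\beta k-\alpha k^2)a_k+2\beta\sum_{m\geq1}m\,\overline{b_m}\,a_{k+m}.
\end{equation}
\end{proposition}

\begin{proof}
Multiplying \eqref{base} by $\psi$, we get
$$
\psi_t=\alpha\psi_{xx}+\beta\psi|D|\phi.
$$
Let $D=-i\partial_x$. The symbol $|m|-m$ vanishes for $m\geq0$, and $b_{-m}=\overline{b_m}$. Therefore
$$
|D|\phi=D\phi+2\sum_{m\geq1}m\,\overline{b_m}\,\e^{-imx}.
$$
Since $\psi D\phi=D\psi$, we arrive at
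$$
\psi_t=\alpha\psi_{xx}+\beta D\psi+2\beta\psi\sum_{m\geq1}m\,\overline{b_m}\,\e^{-imx}.
$$
The $k$-th Fourier coefficient of this identity is \eqref{TRI}.
\end{proof}

The $b_m$ depend on all of $\psi$, but we regard them as given coefficients. Then the modes with $k\geq n$ solve a closed linear system, for each $n$. To exploit this, define
$$
\Theta_n=\sum_{k\geq n}(1+k)|a_k|\qquad\text{and}\qquad K=2\beta\sum_{m\geq1}m|b_m|.
$$

\begin{lemma}
\label{tails}
For every $n\geq0$ and almost every $t>0$,
\begin{gather}
\label{single}
|a_n'-(\beta n-\alpha n^2)a_n|\leq K\Theta_{n+1},\\
\label{tail}
\Theta_n'\leq\max_{k\geq n}(\beta k-\alpha k^2)\,\Theta_n+K\Theta_{n+1}.
\end{gather}
Moreover, for every compact interval $I\subset(0,\infty)$ there are $C,\sigma>0$ such that
\begin{equation}
\label{gauss}
|a_k(t)|\leq C\e^{-\sigma k^2},\qquad\forall k\geq0,\ \forall t\in I.
\end{equation}
\end{lemma}

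\begin{proof}
Estimate \eqref{single} is immediate from \eqref{TRI}. Next, $|a_k|$ is locally Lipschitz, and almost everywhere
\begin{equation}
\label{abs}
\ddt|a_k|\leq(\beta k-\alpha k^2)|a_k|+2\beta\sum_{m\geq1}m|b_m||a_{k+m}|.
\end{equation}
We multiply by $1+k$ and sum over $k\geq n$, which is legitimate because $\psi$ is smooth. Since $\sum_{k\geq n}(1+k)|a_{k+m}|\leq\Theta_{n+1}$ for $m\geq1$, we obtain \eqref{tail}.

Finally, let $I\subset[2\tau,T]$ with $\tau>0$. On $[\tau,T]$ the functions $\beta$ and $K$ are bounded, and $\alpha\geq\alpha_0>0$. For all large $n$, \eqref{tail} then gives $\Theta_n'\leq-\frac12\alpha_0n^2\Theta_n$ on this interval. Hence $\Theta_n(t)\leq\Theta_0(\tau)\e^{-\alpha_0\tau n^2/2}$ on $I$, and \eqref{gauss} follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Family of Energy Inequalities}
\label{S7}

\noindent
For $\eps\in(0,\frac12]$, take the weights $w_0=1$ and $w_k=2\eps^{-k}$ for $k\geq1$. We introduce the functionals
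$$
G_\eps=\sum_{k\geq0}w_k|a_k|,\qquad\Lambda_\eps=\log G_\eps-\av{\phi},\qquad\kappa_\eps=\frac1{G_\eps}\sum_{k\geq0}kw_k|a_k|.
$$
They are finite for $t>0$ by \eqref{gauss}. The number $\kappa_\eps$ is the mean of the probability distribution $\pi_k=w_k|a_k|/G_\eps$.

\begin{lemma}
\label{geo}
For every $\eps\in(0,\frac12]$ and $m\geq1$,
\begin{equation}
\label{lower}
|b_m|\leq\max\phi-\av{\phi}\leq\Lambda_\eps.
\end{equation}
Besides,
\begin{equation}
\label{upper}
\Lambda_{1/2}\leq2\kappa_{1/2}+2\|\phi_x\|+3.
\end{equation}
\end{lemma}

\begin{proof}
The number $-b_m$ is a Fourier coefficient of the nonnegative function $\max\phi-\phi$, so its modulus is at most the mean of that function. Also $\max\psi\leq G_\eps$. This proves \eqref{lower}.

Let now $\eps=\frac12$ and $\kappa=\kappa_{1/2}$. By Markov's inequality, $\sum_{k\leq2\kappa}\pi_k\geq\frac12$. Using \eqref{a0},
$$
G_{1/2}\leq2a_0\sum_{k\leq2\kappa}w_k\leq2^{2\kappa+3}\max\psi.
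$$
Taking logarithms and applying \eqref{sob}, we get \eqref{upper}.
\end{proof}

In the following inequality the nonlinear term has a factor $\eps$, and the parameter may move with time.

\begin{lemma}
\label{family}
Let $\eps=\eps(t)\in(0,\frac12]$ be of class $C^1$. Then $\Lambda_\eps$ is locally Lipschitz for $t>0$, and almost everywhere
$$
\ddt\Lambda_\eps+\alpha\big(\kappa_\eps^2+\|\phi_x\|^2\big)\leq\Big(\beta-\frac{\eps'}{\eps}\Big)\kappa_\eps+8\beta\eps\Lambda_\eps.
$$
\end{lemma}

\begin{proof}
Estimate \eqref{gauss} allows us to differentiate $G_\eps$ term by term. We have $w_k'=-k(\eps'/\eps)w_k$ and $w_k\leq\eps^mw_{k+m}$. Thus \eqref{abs} yields
$$
\ddt\log G_\eps\leq\Big(\beta-\frac{\eps'}{\eps}\Big)\kappa_\eps-\alpha\sum_{k\geq0}k^2\pi_k+2\beta\sum_{m\geq1}m\eps^m|b_m|.
$$
By the Cauchy-Schwarz inequality, $\sum k^2\pi_k\geq\kappa_\eps^2$. By \eqref{lower},
$$
\sum_{m\geq1}m\eps^m|b_m|\leq\frac{\eps}{(1-\eps)^2}\Lambda_\eps\leq4\eps\Lambda_\eps.
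$$
It remains to subtract \eqref{mean}.
\end{proof}

A first consequence is a bound on the speed over unit time intervals which depends neither on $\nu$ nor on the datum.

\begin{proposition}
\label{universal}
There is an absolute constant $C$ such that, for every $\nu\in(0,1)$, every solution to \eqref{MS} satisfies
$$
\av{h(t)}-\min h(t)+\int_t^{t+1}\|h_x(s)\|^2\dd s\leq C,\qquad\forall t\geq1.
$$
\end{proposition}

\begin{proof}
Fix $\eps=\frac12$, and write $\Lambda=\Lambda_{1/2}$ and $Z=(\kappa_{1/2}^2+\|\phi_x\|^2)^{1/2}$. By \eqref{upper}, $\Lambda\leq3Z+3$. Lemma \ref{family} gives
$$
\Lambda'+\nu Z^2\leq Z+4\Lambda\leq13Z+12\leq\frac\nu2Z^2+\frac{169}{2\nu}+12.
$$
We also have $Z^2\geq\Lambda^2/18-1$ and $Z^2\geq\|h_x\|^2/4\nu^2$. Hence the nonnegative function $y=\nu\Lambda$ satisfies
$$
y'+\frac{y^2}{72}+\frac{\|h_x\|^2}{16}\leq98.
$$
By Lemma \ref{ODE1}, $y(t)\leq156$ for $t\geq1$. An integration over $(t,t+1)$ now bounds the integral in the statement. Lastly, $\av{h}-\min h\leq2y$ by \eqref{lower}.
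\end{proof}

\begin{proposition}
\label{absorb}
There is a closed ball $\B$ of $\HH\cap H^2(\T)$, with radius depending only on $\nu$, such that
$$S(t)\HH\subset\B,\qquad\forall t\geq3.$$
\end{proposition}

\begin{proof}
Put $u=h_x$. Proposition \ref{universal} and \eqref{energy} bound $\|u(t)\|$, and then $\int_t^{t+1}\|u_x\|^2$, uniformly for $t\geq2$ and for all data. Multiplying the equation
$$u_t+uu_x=\nu u_{xx}+|D|u$$
by $-2u_{xx}$ and using \eqref{sob}, we find
$$
\ddt\|u_x\|^2\leq\frac1{2\nu}\big(1+2\|u_x\|\big)^2\|u_x\|^2.
$$
The uniform Gronwall lemma \cite[Lemma III.1.1]{TEM} then bounds $\|u_x(t)\|$ for $t\geq3$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Family of Invariant Sets}
\label{S8}

\noindent
We first recover from \eqref{TRI} the invariance of the pole ansatz, known from \cite{LC,TFH}.

\begin{proposition}
\label{inv}
Let $\phi$ solve \eqref{base}. If $\psi(0)$ is a trigonometric polynomial of degree at most $n$, then so is $\psi(t)$ for all $t\geq0$, and
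\begin{equation}
\label{top}
a_n(t)=a_n(0)\exp\int_0^t(\beta n-\alpha n^2)\,\dd s.
\end{equation}
In particular, $S(t)\DD_n\subset\DD_n$.
\end{proposition}

\begin{proof}
The solution is smooth up to $t=0$. So \eqref{tail} gives $\Theta_{n+1}'\leq C\Theta_{n+1}$ on each bounded interval $[0,T]$. Since $\Theta_{n+1}(0)=0$, the function $\Theta_{n+1}$ vanishes identically, and \eqref{top} follows from \eqref{TRI}.
\end{proof}

From here to the end of Section \ref{S11} we deal with \eqref{MS} only. We call a solution {\it prepared} if its initial datum belongs to $S(3)\HH$. Every solution is of this kind after a shift of time by $3$ and the addition of a constant. A prepared solution is smooth for $t\geq0$, and $h(t)-\av{h(t)}$ stays in $\B$. By \eqref{sob}, \eqref{mean} and \eqref{a0}, there is $K_0=K_0(\nu)$ such that
\begin{equation}
\label{prep}
K(t)\leq K_0,\qquad\max\phi(t)-\min\phi(t)\leq K_0,\qquad\Theta_0(0)\leq K_0,\qquad a_0(t)\geq1
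\end{equation}
for all $t\geq0$.

\begin{lemma}
\label{decay}
Let $\nu(2n+1)>1$. There is $M=M(\nu,n)$ such that every prepared solution satisfies
$$
\Theta_n(t)\leq M\e^{\lambda_nt},\qquad\forall t\geq0.
$$
\end{lemma}

\begin{proof}
The sequence $\lambda_k$ is strictly decreasing for $k\geq n$. Thus \eqref{tail} becomes
\begin{equation}
\label{ladder}
\Theta_k'\leq\lambda_k\Theta_k+K_0\Theta_{k+1},\qquad k\geq n.
\end{equation}
Fix $\mu\in(\lambda_{n+1},\lambda_n)$, and choose $j>n$ with $\lambda_j+K_0\leq\mu$. Since $\Theta_{j+1}\leq\Theta_j$, we get $\Theta_j(t)\leq K_0\e^{\mu t}$. We now apply \eqref{ladder} and the Gronwall lemma for $k=j-1,\dots,n+1$ in turn. At each step $\lambda_k<\mu$, so $\Theta_k(t)\leq C\e^{\mu t}$. At the last step $k=n$ we have $\lambda_n>\mu$, and the claim follows.
\end{proof}

We shall also need the equation in the coordinates $c_k=a_k/a_0$ of Subsection \ref{coord}. By \eqref{TRI}, it reads
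\begin{equation}
\label{ceq}
c_k'=\lambda_kc_k+\NN_k(c),\qquad\NN_k(c)=2\sum_{m\geq1}m\,\overline{b_m}\,(c_{k+m}-c_kc_m),
\end{equation}
where the $b_m$ are the Fourier coefficients of $\log p_c$. The map $\NN:\U\to\X$ is smooth, satisfies $\NN(c)=O(|c|^2)$ at the origin, and sends $\U\cap P_n\X$ into $P_n\X$. So the semigroup on $\DD_n$ is the flow of the smooth ODE \eqref{ceq} in $\U\cap P_n\X$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Family of Attractors}
\label{S9}

\noindent
The ball $\B$ is compact in $\HH$. By Propositions \ref{absorb} and \ref{inv}, the semigroup has a global attractor $\A$ on $\HH$, and a global attractor $\A_n$ on each $\DD_n$. By maximality,
$$
\A_n\subset\A_{n+1}\subset\A.
$$
The proof of the next lemma follows that of \cite[Lemma 11.1]{DGMP}.

\begin{lemma}
\label{coincide}
For every $n\geq N$, we have $\A_n=\A_N$.
\end{lemma}

\begin{proof}
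Let $n>N$, so that $\lambda_n\leq0$. It suffices to show that $\A_n\subset\DD_{n-1}$, since then $\A_n\subset\A_{n-1}$ by maximality. Consider on $\DD_n$ the continuous functional
$$
J(h)=\big|\av{\e^{-h/2\nu}\e^{-inx}}\big|,
$$
which vanishes exactly on $\DD_{n-1}$. Along a solution, $J(S(t)h)=|a_n(t)|\e^{-\av{\phi(t)}}$. Hence \eqref{top} and \eqref{mean} give
$$
J(S(1)h)=J(h)\exp\Big(\lambda_n-\frac1{4\nu}\int_0^1\|S(t)h\|_\HH^2\,\dd t\Big).
$$
If $J(h)>0$, then $h\ne0$ and the integral is positive, so $J(S(1)h)<J(h)$.

Suppose that the maximum of $J$ on the compact set $\A_n$ is positive, and let it be attained at $v$. We can write $v=S(1)h$ with $h\in\A_n$. The identity above shows that $J(h)>0$, and so $J(h)>J(v)$. This contradicts the choice of $v$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Global Attractor: Proof of Theorems \ref{T1} and \ref{T2}}
\label{S10}

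\noindent
The sets $\DD_n$ fill only a dense part of $\HH$. Lemma \ref{decay} lets us pass from them to the whole space.

Let $\mathcal C\subset\U$ be the set of coordinates of the elements of $\B$. Since $\B$ is compact in $\W$, the set $\mathcal C$ is compact in $\X$. The derivatives of $\Psi$ and $\NN$ are therefore bounded on a neighborhood of $\mathcal C$. So there are $\delta,L>0$, depending only on $\nu$, with the following property: every closed ball of radius $\delta$ centered in $\mathcal C$ lies in $\U$, and $\Psi$ and $\NN$ are $L$-Lipschitz on it.

Let $c(t)\in\mathcal C$ be the coordinates of a prepared solution. Then
$$|c-P_nc|=\Theta_{n+1}/a_0.$$
When this number is at most $\delta$, we compare $\Psi(c)$ with $\Psi(P_nc)\in\DD_n$. Otherwise we compare it with $0\in\DD_n$. In both cases,
\begin{equation}
\label{distance}
\dist_\HH(\Psi(c(t)),\DD_n)\leq C(\nu)\,\frac{\Theta_{n+1}(t)}{a_0(t)}.
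\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
The first assertion follows from \eqref{distance}, \eqref{prep} and Lemma \ref{decay}.

For the second, we use the Lyapunov-Perron argument of inertial manifold theory (cf.\ \cite{FST}). It is enough to treat prepared solutions. Take $n$ so large that
$$
\lambda_n<0\qquad\text{and}\qquad\lambda_n-\lambda_{n+1}\geq2L,
$$
and write $\mu=\lambda_{n+1}$. By Lemma \ref{decay}, $|c(t)-P_nc(t)|\leq M\e^{\mu t}$ for some $M=M(\nu,n)$. Choose $T\geq0$ with $2M\e^{\mu T}\leq\delta$. Let $A$ be the diagonal operator on $P_n\X$ with entries $\lambda_1,\dots,\lambda_n$. These are all at least $\lambda_n$, so $\e^{(t-s)A}$ has norm at most $\e^{\lambda_n(t-s)}$ for $s\geq t$.

Consider the continuous functions $d:[T,\infty)\to P_n\X$ with $|d(t)|\leq M\e^{\mu t}$. They form a complete metric space for the norm $\sup\e^{-\mu t}|d(t)|$. On this space define
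$$
\mathcal Fd(t)=-\int_t^\infty\e^{(t-s)A}P_n\big[\NN(P_nc(s)+d(s))-\NN(c(s))\big]\dd s.
$$
Both arguments of $\NN$ lie in the ball of radius $\delta$ about $c(s)$. Therefore
$$
|\mathcal Fd(t)|\leq\frac{2LM}{\lambda_n-\mu}\,\e^{\mu t}\leq M\e^{\mu t}.
$$
In the same way, $\mathcal F$ has Lipschitz constant at most $L/(\lambda_n-\mu)\leq\frac12$. Let $d$ be its fixed point, and put $\tilde c=P_nc+d$. Then
$$
\tilde c'=A\tilde c+P_n\NN(\tilde c)=A\tilde c+\NN(\tilde c),
$$
so $\Psi(\tilde c(t))$ is a trajectory of the semigroup in $\DD_n$ for $t\geq T$. Finally,
$$
\|\Psi(c(t))-\Psi(\tilde c(t))\|_\HH\leq2LM\e^{\mu t}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We have $\nu(N+2)>1$, and $\A=S(t)\A$ for every $t$. Hence Theorem \ref{T2} with $n=N+1$ shows that $\A$ lies in the closed set $\DD_{N+1}$. By maximality and Lemma \ref{coincide},
$$
\A=\A_{N+1}=\A_N\subset\DD_N.
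$$
As a compact subset of a smooth manifold of dimension $2N$, the attractor has fractal dimension at most $2N$.

On the other hand, $\lambda_1,\dots,\lambda_N>0$, so the origin is a source for the ODE \eqref{ceq} in $P_N\X$. Every point of $\DD_N$ near $0$ therefore lies on a bounded complete trajectory, and belongs to $\A$. Thus $\A$ contains an open subset of $\DD_N$, and its Hausdorff dimension is at least $2N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Flame Speed: Proof of Theorem \ref{T3}}
\label{S11}

\noindent
We may assume that the solution is prepared. The argument has four steps.

\medskip
\noindent
{\bf Step 1.} Define the growth exponents
$$
\chi_k=\limsup_{t\to\infty}\frac1t\log\Theta_k(t)\in[-\infty,\infty].
$$
They are nonincreasing in $k$. By \eqref{tail} and \eqref{prep}, we have $0\leq\chi_0<\infty$. By Lemma \ref{decay}, $\chi_k\to-\infty$. So there is a largest index $n$ with $\chi_n=\chi_0$.

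Pick a real number $\mu$ with $\chi_{n+1}<\mu<\chi_n$. Then $\Theta_{n+1}=O(\e^{\mu t})$, and \eqref{single} gives
$$
a_n'-\lambda_na_n=O(\e^{\mu t}).
$$
Since $\Theta_n=(1+n)|a_n|+\Theta_{n+1}$ has exponent $\chi_n>\mu$, the only possibility in Lemma \ref{ODE2} is
\begin{equation}
\label{dominant}
\lambda_n>\mu,\qquad a_n(t)=\ell\e^{\lambda_nt}+O(\e^{\mu t}),\qquad\ell\ne0.
\end{equation}
Hence $\lambda_n=\chi_0\geq0$, which means that $n\leq1/\nu$. Moreover, $\Theta_n=O(\e^{\lambda_nt})$.

\medskip
\noindent
{\bf Step 2.} We descend from $k=n-1$ to $k=0$. Suppose that $\Theta_{k+1}=O(\omega\e^{\lambda_nt})$, with $\omega=1$ or $\omega=1+t$, and apply \eqref{single} and Lemma \ref{ODE2} to $a_k$.

If $\lambda_k<\lambda_n$, then $\Theta_k=O(\omega\e^{\lambda_nt})$. The same is true if $\lambda_k>\lambda_n$, because the coefficient of $\e^{\lambda_kt}$ must vanish, as $\chi_k\leq\chi_0=\lambda_n$. If $\lambda_k=\lambda_n$, we lose a factor $1+t$. This last case requires $k+n=1/\nu$. So it occurs at most once, and never when $1/\nu\notin\N$. We conclude that
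$$
\Theta_0=O(\omega\e^{\lambda_nt}),
$$
where $\omega=1+t$ in general, and $\omega=1$ if $1/\nu\notin\N$.

\medskip
\noindent
{\bf Step 3.} By \eqref{a0} and \eqref{dominant}, for all large $t$,
$$
\tfrac12|\ell|\e^{\lambda_nt}\leq a_0(t)\leq\max\psi(t)\leq2\Theta_0(t)\leq C\omega(t)\e^{\lambda_nt}.
$$
The oscillation of $\phi=\log\psi$ is bounded by \eqref{prep}. Therefore
$$
\|\phi(t)-\lambda_nt\|_{L^\infty}\leq C+\log\omega(t).
$$
Multiplying by $2\nu$, we obtain the estimate for $h+U_nt$. The limit of the time averages follows from $-\av{h}'=\frac12\av{h_x^2}$. Besides, $\Theta_{n+1}/a_0=O(\e^{(\mu-\lambda_n)t})$, so \eqref{distance} gives the exponential convergence to $\DD_n$.

\medskip
\noindent
{\bf Step 4.} The flat front has speed $U_0=0$. For $1\leq n\leq N$, take the classical cellular solution
$$
\psi=\e^{\lambda_nt}|1+\varrho\e^{inx}|^2,\qquad\varrho=\Big(\frac{1-\nu n}{1+\nu n}\Big)^{1/2}.
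$$
Here $b_n=\varrho$, and the only equation in \eqref{TRI} that needs checking is the one for $k=0$. It reads $\lambda_n(1+\varrho^2)=2n\varrho^2$, which holds. The corresponding front $h=-2\nu\log\psi$ has speed $U_n$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Expanding Flames: Proof of Theorem \ref{T4}}
\label{S12}

\noindent
We use the variables \eqref{exvar}. The lower bound on $R$ is \eqref{Rlow}, which also gives
\begin{equation}
\label{integrals}
\int_0^t\beta\,\dd s\leq\gamma\log\Big(1+\frac t{R_0}\Big)\qquad\text{and}\qquad\int_0^t\alpha\,\dd s\leq\frac\nu{R_0}.
\end{equation}

\subsection{The upper bound}
It suffices to estimate $\max\phi(T)$ for $T\geq1$. We move through the family of functionals by choosing
$$
\eps(t)=\tfrac12\exp\Big(-\int_t^T\beta\,\dd s\Big),\qquad1\leq t\leq T.
$$
Then $\eps'=\beta\eps$, so the first term on the right-hand side in Lemma \ref{family} vanishes. Put
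$$
\mathcal L(t)=\log G_{\eps(t)}(t)=\Lambda_{\eps(t)}(t)+\av{\phi(t)}.
$$
Since $\av{\phi}\geq0$, we have $0\leq\Lambda_\eps\leq\mathcal L$. Adding \eqref{mean} to the inequality of Lemma \ref{family}, we get
$$
\mathcal L'\leq8\eps'\mathcal L.
$$
As $\int_1^T\eps'\,\dd t\leq\frac12$, the Gronwall lemma and \eqref{lower} yield
$$
\max\phi(T)\leq\mathcal L(T)\leq\e^4\mathcal L(1).
$$
Let $s=\log(1/\eps(1))$, and apply \eqref{gauss} at time $1$. Its constants $C,\sigma$ do not depend on $T$. Since $ks-\sigma k^2/2\leq s^2/2\sigma$,
$$
\mathcal L(1)\leq\log\Big(2C\sum_{k\geq0}\e^{ks-\sigma k^2}\Big)\leq\frac{s^2}{2\sigma}+C'.
$$
By \eqref{integrals}, $s\leq\log2+\gamma\log(1+T/R_0)$. Recalling that $r=R_0+t+2\nu\phi$, we obtain the upper bound.

\subsection{Optimality}
We identify the data of mean $R_0$ with $\phi(0)\in\HH$. Set $\theta=\gamma^2R_0/16$, and let $j\in\N$ be so large that $t\geq\theta\log^2t$ for $t\geq j$. Let $\mathcal G_j$ be the set of data such that
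$$
\max_xr(x,t)-t>\theta\log^2t\qquad\text{for some }t\geq j.
$$
It is open by continuous dependence. We show that it is dense. Then the intersection of the sets $\mathcal G_j$ is the required residual set.

Let $p$ be a strictly positive trigonometric polynomial. For large $n$, consider the datum
$$
\phi(0)=\log(p+\e^{-n}\cos nx)-\av{\log(p+\e^{-n}\cos nx)}.
$$
As $n\to\infty$, it converges in $\HH$ to $\log p-\av{\log p}$, and such limits are dense in $\HH$. So it is enough to prove that this datum belongs to $\mathcal G_j$ for all large $n$. Below, $C$ does not depend on $n$.

If $R(t)>R_0+2t$ for some $t\geq j$, then $\max_xr-t>t\geq\theta\log^2t$, and we are done. Otherwise,
$$
\int_0^t\beta\,\dd s\geq\int_j^t\frac{\gamma\,\dd s}{R_0+2s}\geq\frac\gamma2\log t-C,\qquad\forall t\geq j.
$$
Here $\psi(0)$ has degree $n$, and $\log|a_n(0)|\geq-Cn$. Hence \eqref{a0}, \eqref{top} and \eqref{integrals} give
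$$
\max\phi(t)\geq\log|a_n(t)|\geq\frac{\gamma n}2\log t-\frac{\nu n^2}{R_0}-Cn.
$$
Choose $t$ with $\log t=4\nu n/(\gamma R_0)$. For large $n$ we have $t\geq j$, and
$$
\max_xr(x,t)-t\geq\frac{2\nu^2n^2}{R_0}-Cn>\frac{\nu^2n^2}{R_0}=\theta\log^2t.
$$
This completes the proof.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
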